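\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\les}{\lesssim}
\newcommand{\LL}{\bar L}
\newcommand{\dbarb}{\bar\partial_b}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\Rre}{Re}
\DeclareMathOperator{\WF}{WF_a}
\DeclareMathOperator{\Div}{div}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Treves' Conjecture on CR Manifolds]{Treves' Conjecture Fails on Pseudoconvex Hypersurfaces in $\C^2$}
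\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a real analytic pseudoconvex hypersurface in $\C^2$ whose weakly pseudoconvex points form a single curve. The curve is transverse to the complex tangent space and the type is constant along it, so every Poisson--Treves stratum is symplectic. We prove that the Szeg\H o projection nevertheless fails to preserve local real analyticity, and that neither $\dbarb$ (modulo its nullspace) nor the sub-Laplacian $X^2+Y^2$ is analytic hypoelliptic. The obstruction is a pole of a one-parameter family of weighted operators on $\C$, which we reach by a complex contact deformation of the hypersurface.
\end{abstract}

\section{Introduction.}\label{sec:intro}

In this paper we disprove Treves' conjecture on analytic hypoellipticity for three-dimensional CR manifolds. Let $M\subset\C^2$ be a real analytic pseudoconvex hypersurface of finite type, with CR vector field $\LL=X+iY$. Solutions of $(X^2+Y^2)u=f$ are smooth where $f$ is smooth, and so is the canonical solution of $\LL u=f$. The problem is to decide when ``smooth'' can be replaced by ``real analytic''. Treves \cite{Tre99} attaches to a sum of squares a stratification of its characteristic set, defined by the rank of the symplectic form and the vanishing of Poisson brackets. He conjectures that analytic hypoellipticity holds exactly when all strata are symplectic. On $M$, this predicts analyticity when the weakly pseudoconvex points form a transverse curve along which the type is constant. We show that the prediction is false for both equations.

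\subsection{Earlier work on analytic hypoellipticity.}
At strictly pseudoconvex points, analytic regularity is due to Treves \cite{Tre78} and Tartakoff \cite{Tar80}. M\'etivier \cite{Met81} and Sj\"ostrand \cite{Sjo83} prove microlocal versions, and Geller \cite{Gel90} treats $\dbarb$ in dimension three. Grigis and Sj\"ostrand \cite{GS85} obtain positive results for certain Levi forms that degenerate along a transverse curve.

Christ and Geller \cite{CG92} give the first pseudoconvex counterexample for $\dbarb$. Christ \cite{Chr94} shows that a curve of weakly pseudoconvex points \emph{tangent} to the span of $X$ and $Y$ is an obstruction. These negative results agree with the conjecture; see \cite[\S10]{Chr99} for a discussion of the CR case.

For general sums of squares, Albano, Bove, and Mughetti \cite{ABM18} and Bove and Mughetti \cite{BM17} disprove the sufficiency part of the conjecture. Their operators use at least four variables and more than two vector fields, and they do not come from CR structures. See \cite{BM20} for a survey, and \cite{Chr96,BM26} for two vector fields in the plane. We know of no earlier counterexample for $\dbarb$, for a Szeg\H o projection, or for two vector fields in $\R^3$.

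\subsection{The relationship with one-parameter families.}
Raich \cite{Rai06} studies a polynomial model $\{\Imm z_2=p(z_1)\}$ through the partial Fourier transform in $t=\Rre z_2$. The transform turns $\dbarb$ into the family $\p_{\bar z}+\tau p_{\bar z}$ on $\C$. Estimates uniform in $\tau$ follow once an oscillating factor, the twist, is removed.

Our hypersurface is not invariant under translation in $t$. However, at high frequency and near a certain curve, it is modeled on this family with
\[
p(z)=\tfrac1{36}|z|^6+\tfrac c4|z|^2,
\]
where $c$ is a high power of $t$. The curve consists of strictly pseudoconvex points for $t\ne0$, so the stratification does not see it. A small rotation of $t$ in the complex plane moves $c$ to a value at which the model operator is not invertible. For complex $t$ the twist is exponentially large, and we remove it by flowing along a contact vector field for complex time. A convexity argument then shows that analytic regularity would give a uniform bound around the pole, which is impossible.

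Several ingredients are borrowed. Nonlinear eigenvalues appear as obstructions in \cite{CG92,Chr94,Chr96}. A loss of analyticity that propagates in frequency over one point goes back to M\'etivier \cite{Met81b}. Hiding a degeneracy inside a symplectic stratum is the idea of \cite{ABM18}. The use of complex deformations follows Aguilar and Combes \cite{AC71} and Sj\"ostrand \cite{Sjo82}.

\section{Main Results.}\label{sec:results}

For a positive integer $k$ and $q=(x,y,t)\in\R^3$, let
\begin{gather*}
r_1=x^2+y^2,\qquad r_2=x^2+(y-t)^2,\qquad \lambda=x^6+r_1^3\,(r_2^2+t^{2k}),\\
a=\int_0^x\lambda(x',y,t)\,dx',\qquad X=\p_x,\qquad Y=\p_y-a\,\p_t,\qquad \LL=X+iY.
\end{gather*}
Then $[X,Y]=-\lambda\p_t$. The CR structure defined by $\LL$ is real analytic, so near $0$ it is that of a real analytic hypersurface $M\subset\C^2$. Its Levi form is $\lambda\geq0$.

\begin{Proposition}\label{prop:strata}
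The weakly pseudoconvex points of $M$ are the points of the $t$-axis, and each has type $8$. All Poisson--Treves strata of $X^2+Y^2$ are symplectic.
\end{Proposition}

\begin{proof}
The function $\lambda$ vanishes only where $x=y=0$. It vanishes there to order $6$, and $\p_x^6\lambda>0$. The characteristic set consists of the covectors $\tau(dt+a\,dy)$ with $\tau\neq0$, and it is symplectic where $\lambda\ne0$. Over the $t$-axis the symplectic form restricts to $d\tau\wedge dt$, all brackets of length at most $7$ vanish, and $(\operatorname{ad}X)^7Y$ is elliptic. The strata are therefore the components of these two symplectic manifolds.
\end{proof}

\begin{Theorem}\label{thm:squares}
If $k$ is sufficiently large, there is a $C^\infty$ solution of $(X^2+Y^2)u=0$ near $0\in\R^3$ that is not real analytic at $0$.
\end{Theorem}

Let $\Omega\subset\C^2$ be any smoothly bounded pseudoconvex domain whose boundary agrees with $M$ near $0$. Such domains exist \cite{Ama84,Bel86}. Give $b\Omega$ a smooth positive density that is real analytic near $0$, for instance surface measure. Let $S$ be the Szeg\H o projection of $L^2(b\Omega)$ onto $\ker\dbarb$.

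\begin{Theorem}\label{thm:szego}
If $k$ is sufficiently large, there is a function $f\in C^\infty(b\Omega)$, real analytic near $0$, such that $Sf$ is not real analytic at $0$. Consequently, there is an $L^2$ function $v$ near $0$ such that $\LL\LL^*v$ is real analytic but $\LL^*v$ is not real analytic at $0$.
\end{Theorem}

The lower bound on $k$ is an absolute constant, which we do not compute.

\section{Notation and Definitions.}\label{sec:notation}

\subsection{The operator and the scales.}
We prove the two theorems together. Let $\kappa=0$ and $P=-(X^2+Y^2)$, or let $\kappa=1$ and $P=\LL\LL^*$. With $D_t=-i\p_t$,
\[
P=-(X^2+Y^2)+\kappa\lambda D_t+e_1X+e_2Y+e_0,
\]
where the $e_j$ are real analytic. Assume $k\ge8$. For small $\ep>0$, set
\[
\ell=\ep^{k/2},\qquad T=\ep^{-3k-6},\qquad h=(T\ep)^{-1}.
\]
Thus $T\ep^6\ell^6=1$ and $\ell\le\ep^4$. The symbol $o(1)$ refers to $\ep\to0$. Constants never depend on $\ep$, and in Sections \ref{sec:model} and \ref{sec:flow} they do not depend on $k$.

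Near the curve $\{x=0,\ y=t\}$ we use the coordinates
\[
Z=(Z_1,Z_2)=\Big(\frac x\ell,\frac{y-t}\ell\Big),\qquad s=\frac t\ep .
\]
Write $\p_j=\p/\p Z_j$, $B_L=\{|Z|<L\}$, and
\[
\rho=Z_1^2+Z_2^2,\qquad\lambda_*=\rho^2,\qquad a_*=\int_0^{Z_1}\lambda_*\,dZ_1 .
\]
Locally uniformly in complex $(Z,s)$,
\begin{equation}\label{eq:scaled}
\begin{gathered}
\ell X=\p_1,\qquad
\ell Y=(1+o(1))\p_2-\big(s^6(a_*+s^{2k}Z_1)+o(1)\big)h\p_s,\\
\ell^2\lambda\p_t=\big(s^6(\lambda_*+s^{2k})+o(1)\big)h\p_s+o(1)\p_2 .
\end{gathered}
\end{equation}

\subsection{Known results.}
Let $\tau$ be the variable dual to $t$, and let $\WF$ be the analytic wave front set.
\begin{enumerate}
\item[(F1)] $\WF(u)\setminus\WF(Pu)$ lies in the characteristic set \cite[Theorem 8.6.1]{Hor90}. Over points where $\lambda>0$, it does not meet $\{\tau>0\}$, and it is empty there if $\kappa=0$ \cite{Met81,Sjo83}.
\item[(F2)] CR distributions on $M$ extend holomorphically to the pseudoconvex side \cite{BF78,BER99}, so their analytic wave front sets lie in $\{\tau>0\}$. Hence, if $\LL^*v$ is analytic, then $\WF(v)\subset\{\tau<0\}$. To see this, use the Cauchy--Kovalevskaya theorem to remove the right side and the term of order zero, and then conjugate.
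\item[(F3)] $\dbarb$ has closed range in $L^2(b\Omega)$ \cite{BS86,Koh86}.
\item[(F4)] There are Fourier multipliers $0\le m_\pm\le1$ with $m_++m_-=1$ such that $\WF(m_\pm(D)v)\subset\WF(v)\cap\{\pm\tau\ge0\}$ for $v\in L^2(\R^3)$ \cite[Theorem 8.4.11 and Corollary 8.4.13]{Hor90}.
\item[(F5)] A locally bounded sequence of (pluri)subharmonic functions has a subsequence converging in $L^1_{\rm loc}$. If the limit is at most a continuous function $\psi$, then the subsequence is at most $\psi+o(1)$ on compact sets \cite[Theorem 4.1.9]{Hor90}.
\end{enumerate}
We also use two elementary facts.
\begin{enumerate}
\item[(F6)] Suppose a continuous linear map from a Banach space to distributions takes values in functions analytic near a compact set. By Baire's theorem, it is then bounded into the bounded holomorphic functions on one fixed complex neighborhood of that set.
\item[(F7)] Let $u$ be holomorphic on a fixed complex neighborhood $U$ of a compact set in $\R^3$. Suppose $|u|\le Ae^n$, where $n\ge1$, and $\|u\|_{L^2(U\cap\R^3)}\le A$. Then $|u(q)|\le Cn^CAe^{Cn|\Imm q|}$ on a smaller fixed neighborhood. Indeed, $u$ is locally within $O(A)$ of a Taylor polynomial of degree $O(n)$, to which the inequalities of Nikolskii and Bernstein--Walsh apply.
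\end{enumerate}

\section{Properties of the model family.}\label{sec:model}

Replacing $h\p_s$ by a constant in \eqref{eq:scaled} leads to the operators
\begin{align*}
\Box(\tau,c)&=-\p_1^2-\big(\p_2-i\tau(a_*+cZ_1)\big)^2+\kappa\tau(\lambda_*+c),\\
\LL(\tau,c)&=\p_1+i\p_2+\tau(a_*+cZ_1)
\end{align*}
on $\R^2$. For $\tau_0>0$, let $\cH=\cH_{\tau_0}$ be the Hilbert space with norm
\[
\|w\|_{\cH}^2=\int|\p_1w|^2+|(\p_2-i\tau_0a_*)w|^2+(1+\lambda_*)|w|^2 .
\]
We write $\cH(B_L)$ when the integral is taken over $B_L$. The space $C_c^\infty(\R^2\setminus0)$ is dense in $\cH$. The first two terms dominate $\int\tau_0\lambda_*|w|^2$ by commutation, and hence they dominate the whole norm.

For complex $\tau$ we deform $\R^2$. Let $\Xi_\alpha$ be the flow of $-(a_*/\lambda_*)\p_1$. This field is homogeneous of degree one and holomorphic in a conic neighborhood of $\R^2\setminus0$. So for small complex $\alpha$, the map $\Xi_\alpha:\R^2\to\C^2$ is defined, has derivative $I+O(|\alpha|)$, and satisfies $a_*\circ\Xi_\alpha=e^{-\alpha}a_*$. For $\tau=\tau_0e^\alpha$, let $Q=Q(\tau_0,\alpha,c)$ be the pullback of $\Box(\tau,c)$ by $\Xi_\alpha$. Integrating by parts against the Jacobian $J_\alpha$ of $\Xi_\alpha$ realizes $Q$ as a bounded operator $\cH\to\cH^*$.

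\begin{Proposition}\label{prop:spectrum}
There is a discrete set $\cS\subset\C\setminus0$ such that, for small $|\alpha|$, $Q$ is invertible if and only if $c\tau^{2/3}\notin\cS$. The set $\cS$ contains a point $c_*$ with $\Imm c_*<0$.
\end{Proposition}

\begin{proof}
The pullback of $\p_2-i\tau a_*$ is $\p_2-i\tau_0a_*+O(|\alpha|)\p_1$, so $Q$ is coercive when $c=0$. The terms containing $c$ are compact, because multiplication by $1+|Z|$ is compact from $\cH$ to $L^2$. Hence $Q$ is a holomorphic Fredholm family of index zero in $(\alpha,c)$. Let $\cS$ be the set of $c$ for which $\Box(1,c)$ is not invertible. It is discrete and omits $0$.

A real dilation reduces to $\tau_0=1$. Fix the value of $c\tau^{2/3}$. Adding a real number to $\alpha$ then conjugates $Q$ by the composition of a real flow map $\Xi$ and a dilation, up to a constant factor. This composition preserves $a_*\,dZ_2$, and hence $\cH$. So the set of $\alpha$ for which $Q$ is not invertible is an analytic set invariant under real translations. It is either empty or everything, which proves the first assertion.

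Let $\phi=\rho^3/36+c\rho/4$, so that $\Delta\phi=\lambda_*+c$. A gauge transformation of modulus $e^{O(|Z|^2)}$ replaces the vector potential in $\Box(1,c)$ by $(-\p_2\phi,\p_1\phi)$. It suffices to find a nonreal $c$, in the lower half plane, with a null solution in this gauge that decays like $e^{-\phi}$.

Suppose $\kappa=1$, and write $z=Z_1+iZ_2$. The operator is $-4(\p_{\bar z}+\phi_{\bar z})(\p_z-\phi_z)$. It annihilates
\[
\frac{e^{\phi}}{\bar z}\int_\rho^\infty e^{-2\phi}\,d\rho,
\]
which is smooth at $0$ exactly when $W(c)=\int_0^\infty e^{-\rho^3/18-c\rho/2}\,d\rho$ vanishes. The function $W$ is entire of order $3/2$.

Suppose $\kappa=0$. Radial null solutions satisfy $v''+v'/\rho=(\p_\rho\phi)^2v$, where primes denote $\p_\rho$. Take the regular solution with $v(0)=1$. By the Liouville--Green theorem \cite[Chapter 6]{Olv74}, $W(c)=\lim_{\rho\to\infty}\rho^{3/2}e^{-\phi}v$ is entire, and $v$ is recessive when $W(c)=0$. The error bounds are uniform for $\rho\ge C(1+|c|)^{1/2}$, and Gronwall's inequality covers smaller $\rho$. So $\log|W|\les(1+|c|)^{3/2}$. As $c\to-\infty$, the solution $v\geq1$ is increasing, and the error bounds are uniform for $\rho\ge\rho_1=\sqrt{3|c|}+1$. This gives $W(c)\ge|c|^{-C}e^{-\phi(\rho_1)}$, where $-\phi(\rho_1)\gtrsim|c|^{3/2}$. Again $W$ has order $3/2$.

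An entire function of nonintegral order has zeros. In both cases $W>0$ on $\R$, so the zeros occur in nonreal conjugate pairs.
\end{proof}

\begin{Proposition}\label{prop:pole}
There are polynomials $p_1,p_2$ such that, with $g_j=p_je^{-\rho^3}$, the meromorphic function
\[
R(c)=\int_{\R^2}\big(\Box(1,c)^{-1}\LL(1,c)g_1\big)\,g_2\,dZ
\]
has a pole at $c_*$. Moreover, suppose $\tau=b^6=\tau_0e^\alpha$ with $|\alpha|$ and $|\arg b|$ small, and $b^4c\notin\cS$. If $A\in\cH$ solves $QA=\big(\LL(\tau,c)[g_1(b\,\cdot)]\big)\circ\Xi_\alpha$, then
\begin{equation}\label{eq:pairing}
\int A\;g_2(b\,\Xi_\alpha)\,J_\alpha\,dZ=b^{-3}R(b^4c).
\end{equation}
\end{Proposition}

\begin{proof}
The functions $pe^{-\rho^3}$ are dense in $L^2$. If no choice gave a pole, the meromorphic family $\Box(1,c)^{-1}\LL(1,c):L^2\to\cH$ would be regular at $c_*$. The range of $\LL(1,c_*)$ would then lie in the range of $\Box(1,c_*)$. A nonzero element $w\in L^2$ annihilating the latter range would satisfy $2\p_{\bar z}w=(a_*+c_*Z_1)w$. Then $w$ is an entire function times a function of modulus $\exp(\rho^3/36+O(\rho))$. This forces $w=0$, a contradiction.

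For real $\alpha$, \eqref{eq:pairing} follows by a real change of variables and the dilation $Z\mapsto bZ$. With $\tau_0$ and $b^4c$ fixed, both sides are holomorphic in $\alpha$.
\end{proof}

\begin{Lemma}\label{lem:test}
Let $(\tau_0,\alpha,c)$ range over a compact set on which $Q$ is invertible. Given $K,\eta_1>0$, there are $L$, $C$, and $\psi_1,\dots,\psi_n\in C_c^\infty(B_L\setminus0)$ such that
\[
\|w\|_{L^2(B_K)}\le\eta_1\|w\|_{\cH(B_L)}+C\sum_j\Big|\int w\,Q^t\psi_j\,dZ\Big| .
\]
Here $Q^t$ is the formal transpose of $Q$.
\end{Lemma}

\begin{proof}
Suppose not. Let $L,C,n\to\infty$, with the $\psi_j$ running through a dense sequence. We obtain functions of norm one in $L^2(B_K)$ that are bounded in $\cH(B_L)$. By Rellich's theorem, a subsequence has a nonzero limit $w\in\cH$. For a limiting parameter, $Qw=0$ off the origin, and hence $Qw=0$ in $\cH^*$. This contradicts invertibility.
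\end{proof}

\section{A complex contact deformation.}\label{sec:flow}

Let $\lambda_0=x^6+r_1^3r_2^2$, and define $a_0$ and $Y_0$ from $\lambda_0$ as $a$ and $Y$ were defined from $\lambda$. Write $a_0=x\tilde a$. Then $\tilde a$ is a polynomial in $x^2$, $y^2$, $(y-t)^2$ with positive coefficients, and $\tilde a\sim\lambda_0$ on $\R^3$. Set
\[
\cF=xa_0,\qquad \cG=r_2^3(t^6+r_2),\qquad \nu=\frac{2ty}{r_1+r_2+t^2}=1-\frac{2r_2}{r_1+r_2+t^2}.
\]
Near $0$ we have $0\le\cF\les\cG$. The field $\p_t+\nu\p_y$ is tangent to both lines on which $\lambda_0$ vanishes.

Fix a small $\delta_0>0$. For $\beta>0$, with $\beta\ep$ small, define
\begin{gather*}
w=1-\frac t{\beta\ep}-\Big(\frac{\cF}{t}\Big)^2,\qquad \cB=\{t>0,\ w>0,\ |y|<\delta_0\},\\
G=tw^2,\qquad H=G(1+a_0\nu).
\end{gather*}
Let
\[
V=H\p_t+\xi X+\mu Y_0,\qquad \mu=\frac{XH}{\lambda_0},\qquad \xi=-\frac{Y_0H+H\p_ta_0}{\lambda_0}.
\]
These formulas say that the Lie derivative of $dt+a_0\,dy$ along $V$ annihilates $X$ and $Y_0$. So $V$ preserves the span of $X$ and $Y_0$.

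Let $\Phi_\zeta$ be the flow of $V$ for complex time $\zeta$. A superscript $\zeta$ denotes the pullback of a function or a vector field by $\Phi_\zeta$. Let $g(s)=s(1-s/\beta)^2$, and let $\vp_\zeta$ be the flow of $g(s)\p_s$.

\begin{Lemma}\label{lem:flow}
There is an absolute constant $\theta_0>0$ such that, for $|\zeta|\le3\theta_0$, the map $\Phi_\zeta:\cB\to\C^3$ is defined, locally Lipschitz, and holomorphic in $\zeta$. It has the following properties.
\begin{enumerate}
\item[(a)] Each of $x$, $t$, $w$, $r_1$, $r_2$, $\lambda_0$, $\cF$, $\cG$, $H$ is multiplied by $1+O(|\zeta|)$ under pullback. Moreover,
\[
|x^\zeta-x|+|y^\zeta-y|\les|\zeta|\,w\,(|x|+t),\qquad |t^\zeta-t|\les|\zeta|\,wt,
\]
and $t^\zeta=\ep\vp_\zeta(s)+O(|\zeta|\cF)$.
\item[(b)] The pair $(X^\zeta,Y_0^\zeta)$ is obtained from $(X,Y_0)$ by a matrix $I+O(|\zeta|)$. The Jacobian $J$ of $\Phi_\zeta$ is $1+O(|\zeta|)$.
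\item[(c)] On a complex neighborhood of any compact subset of $(\R^2\setminus0)\times(0,\beta)$, in the coordinates $(Z,s)$,
\[
\Phi_\zeta(Z,s)=\big(\Xi_\alpha(Z)+o(1),\ \vp+o(h)\big),\qquad \vp=\vp_\zeta(s),\qquad e^\alpha=\frac{\vp^6/g(\vp)}{s^6/g(s)} .
\]
Here $\alpha=O(|\zeta|)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Say that $q'\in\C^3$ is $\varrho$-close to $q\in\cB$ if the differences in $x$, $t$, $y$, $y-t$ are at most $\varrho$ times $|x|$, $t$, $r_1^{1/2}$, $r_2^{1/2}$, respectively. For small $\varrho$, the functions $r_1$, $r_2$, $\lambda_0$, $\tilde a$, $\cF$, $\cG$ change by factors $1+O(\varrho)$ between such points. We estimate $V$ at points close to $\cB$.

Regard $G$ as a function of $(t,\cF)$. Its partial derivatives $G_t$ and $G_{\cF}=-4w\cF/t$ are $O(|w|)$. Direct computation gives $\xi=x\xi_1$ and $\mu=G\nu+x\mu_1$, where
\begin{align*}
\lambda_0\mu_1&=(1+a_0\nu)G_{\cF}(\tilde a+\lambda_0)+G\tilde a\,\p_x\nu,\\
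-\lambda_0\xi_1&=(1+a_0\nu)(G_{\cF}\,xY_0\tilde a-G_t\tilde a)+G\big((\p_t+\nu\p_y)\tilde a+\tilde a\,Y_0\nu\big).
\end{align*}
We have $|t\nabla\nu|\les1$, $|t\nu|\les\min(|y|,|t|)$, and $|t(\nu-1)|\les|r_2|^{1/2}$. It follows that
\[
|x\nabla\tilde a|+|t(\p_t+\nu\p_y)\tilde a|\les|\lambda_0|,\qquad\text{and so}\qquad|\xi_1|+|\mu_1|\les|w| .
\]
Also,
\[
Vx=x\xi_1,\qquad Vy=\mu,\qquad Vt=G-\cF\mu_1,\qquad V(y-t)=G(\nu-1)+(x+\cF)\mu_1 .
\]
These are $O(|w|)$ times $|x|$, $\min(|r_1|^{1/2},|x|+|t|)$, $|t|$, and $|r_2|^{1/2}$, respectively. Hence $|V\cF|\les|w\cF|$ and $|Vw|\les|w|$. Therefore the flow exists for small $|\zeta|$, and $\Phi_\zeta(q)$ is $O(|\zeta|w)$-close to $q$. Since $Vt=\ep g(t/\ep)+O(|\cF|)$, Gronwall's inequality completes the proof of (a).

Moving by $\varrho x$ in the direction $X$ or $Y_0$ keeps a point close to $\cB$, because $|xa_0|\les|t|$. By Cauchy's estimates, $xX$ and $xY_0$ applied to $\xi_1$ and $\mu_1$ are bounded. Hence $X\xi$, $Y_0\xi$, $X\mu$, and $Y_0\mu$ are bounded. The same argument bounds $\p_t\xi$ and $\p_t\mu$ locally in $t>0$, so $V$ is locally Lipschitz across the zeros of $\lambda_0$. Since $V$ preserves the span of $X$ and $Y_0$,
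\[
[V,X]=-(X\xi)X-(X\mu)Y_0,\qquad [V,Y_0]=-(Y_0\xi)X-(Y_0\mu)Y_0 .
\]
Moreover, $\Div V=\p_tH+X\xi+Y_0\mu-\mu\,\p_ta_0$ is bounded. Integrating along the flow proves (b).

On the sets in (c), we have $\cF/t=O(h)$, $\nu-1=O(\ell^2/\ep^2)$, and $G\nabla\nu=O(\ell/\ep)$. So $\mu_1=o(1)$, and the formulas above give
\[
Vs=g(s)+o(h),\qquad VZ_2=o(1),\qquad VZ_1=\Big(g'(s)-\frac{6g(s)}s\Big)\frac{a_*}{\lambda_*}+o(1).
\]
The flow of the limiting field is the one stated.
\end{proof}

We decrease $\theta_0$ finitely many times below, always independently of $k$.

\begin{Lemma}\label{lem:curve}
For $0<\theta<\theta_0$, the function $-\Imm\vp_{-i\theta}(s)$ on $[0,\beta]$ has a unique maximum $d(\theta)$, attained at a point $s_\theta$, and
\begin{equation}\label{eq:ridge}
d(\theta)+\Imm\vp_{-i\theta}(s)\sim\theta\,(s-s_\theta)^2/\beta .
\end{equation}
The function $d$ is smooth. If $b=\vp_{-i\theta}(s_\theta)$, then $d'(\theta)=g(b)>0$. There is a sector $\Gamma=\{-\theta_1<\arg b<0\}$ each point of which arises in this way, with $(\beta,\theta)$ depending continuously on $b$.
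\end{Lemma}

\begin{proof}
By scaling, take $\beta=1$. As $\theta\to0$, $-\theta^{-1}\Imm\vp_{-i\theta}\to g$ in $C^2[0,1]$, and $g$ has a unique nondegenerate maximum at $1/3$. At $s_\theta$, the derivative $\p_s\vp_{-i\theta}=g(b)/g(s_\theta)$ is real. So $d'(\theta)=\Rre g(b)=g(b)$. Finally, for general $\beta$, $b=\beta\big(\frac13-\frac{4i}{27}\theta+O(\theta^2)\big)$.
\end{proof}

\section{Consequences of analytic regularity.}\label{sec:solutions}

From now on, we assume that Theorem \ref{thm:squares} is false if $\kappa=0$, and that the first assertion of Theorem \ref{thm:szego} is false if $\kappa=1$. We show that this produces solutions of exponential type $O(T)$. The constant in the type is not under our control. Let
\[
f_\ep=\ell^{-1}p_1(sZ)\,e^{iTt-T\cG},
\]
and note that $T\cG=s^6\rho^3+o(1)$ locally uniformly in $(Z,s)$.

\begin{Lemma}\label{lem:solution}
If $\delta_0$ is small, there is a holomorphic solution $u=u_\ep$ of $Pu=\LL f_\ep$ on a fixed complex neighborhood of $\mathcal J=\{(0,y,0):|y|\le2\delta_0\}$ such that
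\begin{equation}\label{eq:type}
|u(q)|\le T^Ne^{CT|\Imm q|}.
\end{equation}
Moreover, $|u|\le T^N$ on a fixed complex neighborhood of $\mathcal J\cap\{|y|\ge\delta_0/2\}$.
\end{Lemma}

\begin{proof}
Let $\mathcal W=\{|q|<\delta_1,\ |\Imm x|+|\Imm y|<\Imm t\}$. If $\delta_1$ is small, then $\Rre\cG\ge-\Imm t$ on $\mathcal W$, so $|f_\ep|\le T^N$ there. Take $\delta_0\ll\delta_1$. We first construct a bounded linear map $f\mapsto u$ from $H^\infty(\mathcal W)$ to $L^2$ of a neighborhood of $\mathcal J$, with $Pu=\LL f$.

If $\kappa=0$, solve the Dirichlet problem on a small ball. The Lax--Milgram lemma applies because of the Poincar\'e inequality in $x$.

If $\kappa=1$, let $\chi$ be a cutoff equal to $1$ near $\mathcal J$. By (F3), $(I-S)(\chi f)=\LL^*u_1$ near $\mathcal J$, where $u_1\in L^2$ depends linearly and boundedly on $f$. Then $Pu_1=\LL f$ near $\mathcal J$. Since $\WF(f)\subset\{\tau>0\}$, (F1) shows that $\WF(u_1)$ avoids $\{\tau=0\}$. Let $u_\pm=m_\pm(D)(\chi u_1)$. The analytic wave front set of $Pu_-=\LL f-Pu_+$ lies both in $\{\tau<0\}$ and in $\{\tau>0\}$, so $Pu_-$ is analytic near $\mathcal J$. By (F6) and the Cauchy--Kovalevskaya theorem, with zero data on $x=0$, there is a holomorphic $u'$ with $Pu'=Pu_-$ and $|u'|\les\|f\|_{H^\infty(\mathcal W)}$ on a fixed neighborhood of $\mathcal J$. Set $u=u_++u'$. Then $Pu=\LL f$ and $\WF(u)\subset\WF(u_1)\cap\{\tau>0\}$.

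In either case, (F1) shows that $u$ is analytic at each point of $\mathcal J\setminus0$ at which $f$ is analytic. Suppose $f$ is holomorphic on $\{|q|<\delta_1\}$. Then $u$ is also analytic at $0$. For $\kappa=0$ this follows from our assumption, H\"ormander's hypoellipticity theorem, and the Cauchy--Kovalevskaya theorem. For $\kappa=1$ our assumption says that $\LL^*u_1$ is analytic at $0$, and (F2) applies.

Now take $f=f_\ep$, which is $O(e^{CT})$ on $\{|q|<\delta_1\}$. By (F6), $|u|\le e^{CT}$ on a fixed neighborhood of $\mathcal J$. Also $\|u\|_{L^2}\le T^N$, so (F7) gives \eqref{eq:type}. On a fixed complex neighborhood $U_1$ of $\mathcal J\cap\{|y|\ge\delta_0/2\}$, we have $\Rre\cG>|\Imm t|$, and so $|f_\ep|\le T^N$. Apply (F6) to $H^\infty(\mathcal W)\cap H^\infty(U_1)$ to obtain the last assertion.
\end{proof}

Write $F_\zeta=u\circ\Phi_\zeta$, and let $\|\cdot\|$ be the norm of $L^2(\cB,\ep^{-1}dq)$. Note that $\ep^{-1}dq=\ell^2\,dZ\,ds$.

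\begin{Lemma}\label{lem:crude}
On $\cB$, $|F_\zeta|\le T^N\exp(CT|\zeta|\,tw)$.
\end{Lemma}

\begin{proof}
Fix $q\in\cB$. Let $\varsigma=K_0|\zeta|w$, where $K_0$ is an absolute constant chosen below and $\theta_0\ll1/K_0$. Consider the polydisc about $q$ with radius $\varsigma(|x|+t)$ in $x$ and $y$, and radius $\varsigma t$ in $t$. On it, $|\lambda|\les\lambda_0(q)+t$. Since $\cF(q)\le t$, it follows that
\[
|a|+(|x|+t)|\lambda|\les t/(|x|+t)
\]
on the polydisc, where $x$ and $t$ refer to the center. After rescaling to the unit polydisc, $P$ becomes a multiple of an operator $\tilde P$ with uniformly bounded holomorphic coefficients. The pure $(x,y)$ part of its principal term is $-\p_x^2-\p_y^2$.

Restrict $u$ to real $(x,y)$ and complex $t$. It then solves an equation for $\tilde P-C_1\p_t\p_{\bar t}$, which is strongly elliptic on $\R^2\times\C$ if $C_1$ is large. By the interior analytic estimates for elliptic equations \cite{MN57}, $|u|$ is bounded on a fixed fraction of the polydisc by a constant times the sum of two quantities. The first is the supremum of $|u|$ over the points with real $(x,y)$. The second is the supremum of $|\LL f_\ep|$. By Lemma \ref{lem:flow}(a), this smaller polydisc contains $\Phi_\zeta(q)$ if $K_0$ is large.

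The first supremum is at most $T^Ne^{CT\varsigma t}$ by \eqref{eq:type}. For the second, it suffices to check that $\Rre\cG\ge-\varsigma t$ on the polydisc. If $r_2(q)^{1/2}\gg\varsigma(|x|+t)$, then $\Rre\cG\ge0$. Otherwise $r_2(q)^{1/2}\les\varsigma t$, and then $|\cG|\le\varsigma t$.
\end{proof}

By Lemma \ref{lem:flow}(a), and since $\cF\les\cG$, for an absolute constant $c_0>0$ we have
\[
|f_\ep^{-i\theta}|\les\ell^{-1}\exp\big(-h^{-1}\Imm\vp_{-i\theta}(s)-c_0T\cG\big).
\]
Here $T\cG\geq s^6\rho^3$. So \eqref{eq:ridge} gives
\begin{equation}\label{eq:data}
\|f_\ep^{-i\theta}\|\les\cN,\qquad \cN=\cN(\theta)=h^{1/4}e^{d(\theta)/h},
\end{equation}
locally uniformly in $\beta$ and $\theta>0$.

\section{Estimates on the deformed hypersurface.}\label{sec:estimates}

We show that if $F_\zeta$ is concentrated at one frequency for $V$, then it is controlled by the data unless the model family is singular. We measure $F_\zeta$ with the weight
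\[
\omega=T^{1/8}+(\ell+r_2^{1/2})^{-1}.
\]
The real flow preserves $\cB$ except near $|y|=\delta_0$, and it changes $\omega$ and the measure by bounded factors. By the last assertion of Lemma \ref{lem:solution},
\begin{equation}\label{eq:invariance}
\|\omega F_{\zeta+\varsigma}\|\le C\|\omega F_\zeta\|+T^N\qquad(\varsigma\in\R,\ |\varsigma|\le\theta_0,\ |\zeta|\le2\theta_0).
\end{equation}

Throughout this section, $\ep\to0$ along a sequence, $\beta_\ep\to\beta>0$, $\theta_\ep\to\theta\in(0,\theta_0)$, and $\sigma_\ep\to\sigma>0$. We put $\zeta=-i\theta_\ep$ and $F=F_\zeta$. We assume that, for numbers $\cM=\cM_\ep$ with $\liminf h\log\cM>0$,
\begin{equation}\label{eq:H}
\|\omega F_{-i\theta'}\|\le\cM\,e^{\sigma_\ep(\theta'-\theta_\ep)/h}\qquad\text{if }|\theta'-\theta_\ep|\le h^{1/2}.
\end{equation}
For $0<s<\beta$, set
\[
\vp=\vp_{-i\theta}(s),\qquad \tau_0=\frac{\sigma s^6}{g(s)},\qquad \tau=\frac{\sigma\vp^6}{g(\vp)},\qquad c=\vp^{2k},\qquad \gamma(s)=c\,\tau^{2/3}.
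\]
Let $Q_s$ and $\cH_s$ be the corresponding operator and space from Section \ref{sec:model}.

Since $\p_\zeta F_\zeta=VF_\zeta$, we may apply Cauchy's estimates to $e^{-i\sigma_\ep\zeta/h}F_\zeta$ on a disc of radius $h^{1/2}$. By \eqref{eq:invariance} and \eqref{eq:H}, this gives
\begin{equation}\label{eq:conc}
\|\omega(-ihV-\sigma_\ep)^jF\|\les h^{j/2}\cM,\qquad j=0,1,2 .
\end{equation}

\begin{Lemma}\label{lem:energy}
There are a compact interval $I\subset(0,\beta)$, with $s_\theta$ in its interior, and constants $K$ and $C$ such that, for every fixed $L$,
\begin{equation}\label{eq:energy}
\|\omega F\|^2+\int_I\|F(\cdot,s)\|^2_{\cH_s(B_L)}\,ds\le C\cN^2+C\int_I\|F(\cdot,s)\|_{L^2(B_K)}^2\,ds+o(\cM^2).
\end{equation}
\end{Lemma}

\begin{proof}
By Lemmas \ref{lem:solution} and \ref{lem:crude}, for small $\eta>0$ we have $|F|\le\cM^{1/2}$ wherever $tw\le3\eta\ep$ or $|y|\ge\delta_0/2$. That region contributes $o(\cM^2)$, even after multiplication by powers of $T$. Let $I=\{s:s(1-s/\beta)\ge2\eta\}$. Choose $\chi\in C_c^\infty(\cB)$, supported in $\{tw\ge\eta\ep/2\}$, equal to $1$ where $tw\ge\eta\ep$ and $|y|\le\delta_0/2$, and with gradient $O(T^N)$. On the support of $\chi$, both $t$ and $H$ are comparable to $\ep$.

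Write $\nabla_0=(X,Y_0)$ and $E=(-iV-\sigma_\ep/h)F$. By \eqref{eq:conc},
\[
\|F\|\les T^{-1/8}\cM=o(\ep\cM),\qquad \|E\|\les(T\ep)^{1/2}T^{-1/8}\cM .
\]
We have $\p_t=(V-\xi X-\mu Y_0)/H$, and $V$ is invariant under its own flow. Hence, on the support of $\chi$,
\begin{equation}\label{eq:Dt}
D_t^\zeta F=\frac{\sigma_\ep}{hH^\zeta}F+O(\ep^{-1})\big(|E|+|\nabla_0F|\big).
\end{equation}
The same formula holds without the superscripts. Since $V$ is real, it also holds for $\bar F$, with the sign of the main term reversed. The coefficient $\sigma_\ep/(hH^\zeta)$ has size $T$ and argument $O(\theta_0)$.

Let $\mathcal E_1=\|\chi\nabla_0F\|^2$ and $\mathcal E_2=T\|\chi\lambda_0^{1/2}F\|^2$. Pair the identity $\lambda_0D_tF=i[X,Y_0]F$ with $\chi^2\bar F$, integrate by parts, and use \eqref{eq:Dt}. The term containing $E$ is at most a small multiple of $\mathcal E_2$ plus $C\ep^{-2}T^{-1}\|E\|^2=o(\cM^2)$. Therefore
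\begin{equation}\label{eq:E2}
\mathcal E_2\les\mathcal E_1+o(\cM^2).
\end{equation}
Now $\lambda_0\ge x^6$ everywhere, and $\lambda_0\gtrsim\ep^6r_2^2$ where $r_2^{1/2}\ll t\sim\ep$. The Poincar\'e inequality in $x$, at the scales $T^{-1/8}$ and $\ell$, gives
\begin{equation}\label{eq:poincare}
\|\omega F\|^2\les\mathcal E_1+\mathcal E_2+o(\cM^2).
\end{equation}

Next, pull back the equation $Pu=\LL f_\ep$, multiply by $\chi^2\bar FJ$, and integrate by parts on both sides. With respect to $J\,dq$, the divergence of a pulled back field is the pullback of its divergence, which is bounded. By Lemma \ref{lem:flow}(b), the terms coming from $X$ and $Y_0$ have real part at least $\mathcal E_1/2$. By \eqref{eq:Dt}, the main part of the term $\kappa\lambda_0D_t$ has nonnegative real part, and its errors are bounded as above.

The differences $Y-Y_0=-(a-a_0)\p_t$ and $\lambda-\lambda_0$ satisfy
\[
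|(a-a_0)^\zeta|\les\ell^4|x|r_1^3,\qquad |(\lambda-\lambda_0)^\zeta|\les\ell^4r_1^3 .
\]
When we insert \eqref{eq:Dt} in these terms, its errors are harmless, since $\ell^4\ep^{-1}=o(1)$ and $\ell^4\ep^{-1}\|E\|=o(\cM)$. The lower order terms of $P$ are harmless because $\|F\|=o(\cM)$. Using \eqref{eq:data}, \eqref{eq:E2}, and the Cauchy--Schwarz inequality, we obtain
\[
\mathcal E_1+\mathcal E_2\les\cN^2+\|\chi\,U^{1/2}F\|^2+o(\cM^2),\qquad U=T^2\ell^8x^2r_1^6+T\ell^4r_1^3 .
\]
Since $r_1^3\les\ep^6+r_2^3$ and $T\ell^6=\ep^{-6}$,
\[
\frac{U}{T\lambda_0}\les\frac{\ell^2}{r_2}+\frac{\ell^2}{\ep^6}\qquad\text{if } r_2\ge\ell^2 .
\]
For large $K$, the contribution of $|Z|\ge K$ is absorbed by $\mathcal E_2$. For $|Z|\le K$ we have $U\les_K\ell^{-2}$. So $\mathcal E_1+\mathcal E_2$ is bounded by the right side of \eqref{eq:energy}.

Finally, on $B_L\times I$, \eqref{eq:Dt} gives
\[
\ell Y_0F=(\p_2-i\tau_0a_*)F+o(1)\big(|F|+|\nabla_ZF|\big)+O(h|E|),
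\]
and $T\ell^2\lambda_0=s^6\lambda_*(1+o(1))$. Together with \eqref{eq:poincare}, this bounds the left side of \eqref{eq:energy} by $C(\mathcal E_1+\mathcal E_2)+o(\cM^2)$, with $C$ independent of $L$.
\end{proof}

\begin{Lemma}\label{lem:frozen}
If $\psi\in C_c^\infty(\R^2\setminus0)$, then, in $L^2(I)$,
\[
\int F(Z,s)\,Q_s^t\psi\,dZ=\int\ell^2(\LL f_\ep)^\zeta\,\psi\,dZ+o(\cM).
\]
The integral on the right has norm $O(\cN)$.
\end{Lemma}

\begin{proof}
By \eqref{eq:scaled} and Lemma \ref{lem:flow}(c), near $\operatorname{supp}\psi\times I$ we can write
\[
\ell^2P^\zeta=\sum_{|m|+j\le2}A_{mj}\,\p_Z^m(-ihV)^j,
\]
with coefficients that converge in $C^\infty$. Here we use the error $o(h)$ in Lemma \ref{lem:flow}(c): it ensures that pulling back $\p_Z$ creates only a term $o(1)h\p_s$. Replacing $-ihV$ by $\sigma$ replaces the pullback of $h\p_s$ by $i\sigma/g(\vp)$, so the limiting operator becomes $Q_s$. Integrate against $\psi$, move the $Z$ derivatives onto the coefficients and $\psi$, and use \eqref{eq:conc}. The last assertion follows from \eqref{eq:ridge} and
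\begin{equation}\label{eq:datalimit}
\ell^2\LL f_\ep=e^{is/h}\big(\LL(s^6,s^{2k})[g_1(sZ)]+o(1)\big).\qedhere
\end{equation}
\end{proof}

\begin{Corollary}\label{cor:bound}
Let $I'\subset I$ be a closed interval on which $\gamma(s)\notin\cS$. If
\[
\int_{I\setminus I'}\|F(\cdot,s)\|^2_{L^2(B_K)}\,ds=O(\cN^2),
\]
then $\|\omega F\|\le C\cN+o(\cM)$.
\end{Corollary}

\begin{proof}
Apply Lemma \ref{lem:test} to $F(\cdot,s)$ for $s\in I'$, with $\eta_1$ small, and use Lemma \ref{lem:frozen}. Insert the result in \eqref{eq:energy} and absorb the term containing $\eta_1$.
\end{proof}

\section{Proof of the main theorems.}\label{sec:proof}

We improve the bound on $u$ in three lemmas. The first removes the uncontrolled constant from \eqref{eq:type}. Its point is that the frequency of $F_{-i\theta}$ increases with $\theta$, by convexity, while the singular frequencies decrease.

\begin{Lemma}\label{lem:convex}
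Locally uniformly in $\beta>0$ and $0<\theta<\theta_0$,
\[
\limsup_{\ep\to0}\ h\log\|\omega F_{-i\theta}\|\le d(\theta).
\]
\end{Lemma}

\begin{proof}
Take any sequences $\ep\to0$ and $\beta_\ep\to\beta$. The functions $v_\ep(\zeta)=h\log(1+\|\omega F_\zeta\|)$ are subharmonic, and $0\le v_\ep\le C|\zeta|+o(1)$ by Lemma \ref{lem:crude}. By (F5) and \eqref{eq:invariance}, a subsequence converges to a subharmonic function that is independent of $\Rre\zeta$. The limit is therefore a convex function $v(\theta)$ of $\theta=-\Imm\zeta$, with $v(0)=0$. By (F5), it suffices to prove that $v\le d$.

Suppose $v>d$ on an open interval. At almost every $\theta$ in this interval, $v$ is twice differentiable, and $\sigma=v'(\theta)\ge v(\theta)/\theta>0$. Choose a quadratic polynomial $\pi_0$ such that $v-\pi_0$ has a strict local maximum at $\theta$. By (F5) and \eqref{eq:invariance}, the function $v_\ep(-i\theta')-\pi_0(\theta')$ attains its maximum near $\theta$ at points $\theta_\ep\to\theta$, and $v_\ep(-i\theta_\ep)\to v(\theta)$. Then \eqref{eq:H} holds with $\sigma_\ep=\pi_0'(\theta_\ep)$ and $\cM=C\|\omega F_{-i\theta_\ep}\|$. If $\gamma(s)\notin\cS$ for all $s$, then Corollary \ref{cor:bound} with $I'=I$ gives $v(\theta)\le d(\theta)$. This is false. So, for almost every $\theta$ in the interval, $(\theta,v'(\theta))$ belongs to
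\[
\mathcal C=\{(\theta,\sigma):\gamma(s)\in\cS\text{ for some }s\in(0,\beta)\}.
\]

We now describe $\mathcal C$. Parametrize $\vp=\vp_{-i\theta}(s)$ by the complex flow time $\zeta$ from a fixed real point, so that $\Imm\zeta=-\theta$. Then $\frac32\log\gamma=\log\sigma+\Lambda(\zeta)$, where $\Lambda=(3k+6)\log\vp-\log g(\vp)$. Differentiating,
\[
\Lambda'(\zeta)=\Big(1-\frac\vp\beta\Big)\Big(3k+5-(3k+3)\frac\vp\beta\Big).
\]
Since $\Imm\vp<0$ and $\Rre\vp<\beta$, both factors lie in the open first quadrant. Hence $\Imm\Lambda'>0$. Along a curve on which $\gamma$ is constant,
\[
\frac{d\theta}{d\log\sigma}=\Imm\frac1{\Lambda'}<0 .
\]
So $\mathcal C$ is a countable union of graphs of strictly decreasing functions. Each of them meets the graph of the nondecreasing function $v'$ at most once. This is a contradiction.
\end{proof}

\begin{Lemma}\label{lem:pointwise}
Locally uniformly for $(Z,s)\in\C^2\times\Gamma$, $h\log|u|\le-\Imm s+o(1)$.
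\end{Lemma}

\begin{proof}
By \eqref{eq:type}, the plurisubharmonic functions $h\log(1+|u|)$ are at most $C|\Imm s|+o(1)$, locally uniformly in $(Z,s)\in\C^3$. Let $\Psi$ be a subsequential limit. It is bounded above in $Z\in\C^2$ for each $s$, so it depends only on $s$.

Let $b\in\Gamma$ have parameters $(\beta,\theta)$. Apply (F7) to $F_{-i\theta}$ in the variables $(Z,s)$ near $((1,0),s_\theta)$, using Lemma \ref{lem:convex}. This gives
\[
h\log|F_{-i\theta}|\le d(\theta)+C|\Imm(Z,s)|+o(1).
\]
By Lemma \ref{lem:flow}(c), $\Phi_{-i\theta}$ converges there to a local biholomorphism. Passing to the limit, we obtain $\Psi(b)\le d(\theta)=-\Imm b$. Now apply (F5).
\end{proof}

Since $|\arg\vp_{-i\theta}(s)|\les\theta$, there is a smaller sector $\Gamma'=\{-\theta_2<\arg b<0\}$, independent of $k$, such that the curve $\vp_{-i\theta}((0,\beta))$ lies in $\Gamma$ whenever $b\in\Gamma'$.

\begin{Lemma}\label{lem:sharp}
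Let $(\beta,\theta)$ be the parameters of $b$. Then $\|\omega F_{-i\theta}\|\les\cN(\theta)$, locally uniformly on $\{b\in\Gamma':b^{2k+4}\notin\cS\}$.
\end{Lemma}

\begin{proof}
Suppose the ratio tends to infinity along points $b_\ep\to b$, with parameters $(\beta_\ep,\theta^0_\ep)\to(\beta,\theta)$. With $\beta_\ep$ fixed, let $\theta_\ep$ maximize
\[
h\log\big(\|\omega F_{-i\theta'}\|/\cN(\theta')\big)-(\theta'-\theta^0_\ep)^2
\]
over a small fixed interval about $\theta$. The maximum is positive, so $\theta_\ep\to\theta$ by Lemma \ref{lem:convex}. The ratio $\|\omega F_{-i\theta_\ep}\|/\cN(\theta_\ep)$ also tends to infinity. Moreover, \eqref{eq:H} holds with $\cM=C\|\omega F_{-i\theta_\ep}\|$ and $\sigma=d'(\theta)=g(b)$.

At $s=s_\theta$ we have $\tau=b^6$ and $\gamma(s_\theta)=b^{2k+4}\notin\cS$. Let $I'$ be a small interval about $s_\theta$ on which $\gamma\notin\cS$. On $B_K\times(I\setminus I')$, Lemma \ref{lem:pointwise} and \eqref{eq:ridge} show that $F$ is exponentially smaller than $\cN$. Corollary \ref{cor:bound} now shows that the ratio is bounded, a contradiction.
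\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:squares} and \ref{thm:szego}]
Let $b_*$ be the principal $(2k+4)$th root of $c_*$. Then $\Imm b_*<0$, and $b_*\to1$ as $k\to\infty$. Take $k$ so large that $b_*\in\Gamma'$ is very close to $1$. The corresponding $\beta$ is then near $3$, and $\theta$ is small. Let $\mathcal T\subset\Gamma'$ be a small circle about $b_*$ such that $b_*$ is the only point on or inside $\mathcal T$ with $b^{2k+4}\in\cS$.

Let $D=\{|x|,|t|\le\delta_2,\ |y|\le\delta_0\}$ be a fixed real box on which $u$ is defined. Define the entire function
\[
\cI_\ep(b)=\frac1{\sqrt{\pi h}}\int_Du\,\Theta_b\,dZ\,ds,\qquad \Theta_b=p_2(sZ)\exp\Big(-\frac{is}h-\frac{(s-b)^2}h-T\cG\Big).
\]
We claim that $\cI_\ep$ is uniformly bounded on $\mathcal T$, and that
\begin{equation}\label{eq:limit}
\cI_\ep(b)\to b^{-3}R(b^{2k+4})\qquad(b\in\mathcal T).
\end{equation}

Fix $b\in\mathcal T$, with parameters $(\beta,\theta)$, and put $\zeta=-i\theta$. On $D\setminus\cB$, either $|s-\beta/3|\ge\beta/6$ or $\cG\gtrsim\cF\gtrsim\ep$. Since $|\Imm b|$ is small, $\Theta_b$ is exponentially small there, while $|u|\le T^N$.

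By Stokes' theorem, we may replace $\cB$ by $\Phi_\zeta(\cB)$. Indeed, by Lemma \ref{lem:flow}(a) the deformation fixes the boundary of $\cB$ except at $|y|=\delta_0$, where the integrand is exponentially small. Thus
\begin{equation}\label{eq:deformed}
\cI_\ep(b)=\frac1{\sqrt{\pi h}}\int_{\cB}F_\zeta\,\Theta_b^\zeta\,J\,dZ\,ds+o(1).
\end{equation}
By Lemma \ref{lem:flow}(a) and \eqref{eq:ridge},
\begin{equation}\label{eq:kernel}
|\Theta_b^\zeta|\les\exp\Big(-\frac{d(\theta)}h-\frac{(s-s_\theta)^2}{4h}-c_0T\cG\Big).
\end{equation}
We also have $\ell\omega\ge(1+|Z|)^{-1}$. So Lemma \ref{lem:sharp} and the Cauchy--Schwarz inequality give
\[
|\cI_\ep(b)|\les h^{-1/2}\cdot\cN\cdot h^{1/4}e^{-d(\theta)/h}=1 .
\]

To identify the limit, observe that Lemma \ref{lem:sharp} gives \eqref{eq:H} with $\theta_\ep=\theta$, $\sigma_\ep=g(b)$, and $\cM=C\cN$. In particular, the left side of \eqref{eq:energy} is $O(\cN^2)$. With $\vp=\vp_\zeta(s)$, set
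\[
A_\ep(Z)=\frac1{\sqrt{\pi h}}\int_IF_\zeta(Z,s)\exp\Big(-\frac{i\vp}h-\frac{(\vp-b)^2}h\Big)\p_s\vp\,ds .
\]
The weight concentrates at $s_\theta$. So $A_\ep$ is bounded in $\cH_{s_\theta}(B_L)$, with an asymptotic bound independent of $L$. Let $A\in\cH_{s_\theta}$ be a weak subsequential limit. Integrate the identity of Lemma \ref{lem:frozen} against the same weight, and use \eqref{eq:datalimit}. We obtain
\[
Q_{s_\theta}A=\big(\LL(b^6,b^{2k})[g_1(b\,\cdot)]\big)\circ\Xi_\alpha
\]
off the origin, and hence in $\cH^*$. This determines $A$.

By \eqref{eq:kernel}, the region $|Z|>L$ contributes to \eqref{eq:deformed} an amount that tends to $0$ as $L\to\infty$, uniformly for small $\ep$. For $|Z|\le L$, use Lemma \ref{lem:flow}(c) and dominated convergence. It follows that
\[
\cI_\ep(b)\to\int A\,g_2(b\,\Xi_\alpha)J_\alpha\,dZ,
\]
and \eqref{eq:pairing} gives \eqref{eq:limit}.

Since $\cI_\ep$ is entire, dominated convergence yields
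\[
\oint_{\mathcal T}(b-b_*)^j\,b^{-3}R(b^{2k+4})\,db=0\qquad(j\ge0).
\]
So $R$ is regular at $c_*$, which contradicts Proposition \ref{prop:pole}. The assumption made in Section \ref{sec:solutions} is therefore false. This proves Theorem \ref{thm:squares} and the first assertion of Theorem \ref{thm:szego}.

For the second assertion, use (F3) to write $f-Sf=\LL^*v$ near $0$. Then $\LL\LL^*v=\LL f$ is real analytic, while $\LL^*v$ is not.
\end{proof}

\renewcommand{\refname}{References.}
\end{document}
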